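\documentclass[11pt]{article}
\usepackage{times,amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\Ball}{\mathrm{Ball}}
\newcommand{\algbox}[1]{\begin{center}\noindent\fbox{\begin{minipage}[t]{15cm}#1\end{minipage}}\end{center}}

\begin{document}

\title{\bf\Large Spanning Trees of Small Diameter and Cost\\ within an Additive Constant of the Degree Bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study spanning trees that must meet three requirements at once: a bound $b_v$ on the degree of each node $v$, a bound $D$ on the diameter under one edge function, and a bound $C$ on the total cost under another. Without the diameter bound, the degree bounds can be met to within an additive constant. With it, the known algorithms that keep the diameter within a polylogarithmic factor multiply the degree by a factor that grows with the number $n$ of nodes.

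We show that this loss is unnecessary. In any graph that has a tree meeting the three bounds, we find in expected polynomial time a spanning tree with degrees at most $b_v+17$, diameter $O(D\log^{10}n)$ and cost $O(C\log n)$.

The proof has two parts. First, a suitably random low-degree spanning tree can be made shallow by adding $O(\log n)$ edges per node. Second, we prove a general statement about pairs of trees: if a spanning tree can be made shallow with $\Delta$ new edges per node, then $15$ new edges per node suffice, at the price of a factor $O(\Delta^2\log^6 n)$ in the diameter.
\end{abstract}

\noindent{\bf Keywords:} Approximation algorithms, Multicriteria problems, Network design, Bounded-degree trees.

\section{Motivation}\label{sec:motivation}

A tree that carries a message to all the nodes of a network is judged by its cost, by the delay it causes, and by the number of links each node must serve. Marathe, Ravi, Sundaram, Ravi, Rosenkrantz and Hunt \cite{MR+98} organized network design around these three measures: total cost, diameter and degree. They tabulated guarantees for every pair of measures and asked for improvements. For each pair of different measures, both factors in their table are logarithmic or worse.

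Such a factor is especially harmful in the degree. A degree bound usually describes hardware, and is often a small number. A node with four links may be given a few more, but not a number that grows with the network. For the pair (Degree, Total cost), the factor has since been replaced by an additive constant \cite{Go06,SL15}. For the pair (Degree, Diameter), nothing of this kind was known. Even for a graph with a spanning binary tree of logarithmic depth, we know of no earlier polynomial-time algorithm that finds a spanning tree of constant degree and polylogarithmic depth.

This paper gives such an algorithm, and it controls the cost as well. The input is an undirected graph $G=(V,E)$ with $n\ge2$ nodes. Each edge $e$ has a length $\ell(e)\ge 0$ and an unrelated cost $c(e)\ge0$. Each node has an integer bound $b_v$, and two budgets $D$ and $C$ are given. A spanning tree is {\em feasible} if every node $v$ has degree at most $b_v$, its diameter under $\ell$ is at most $D$, and its total cost is at most $C$. We call this the (Degree, Diameter, Total cost, Spanning tree) problem.

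Section \ref{sec:previous} reviews earlier work and Section \ref{sec:contributions} states the results. Section \ref{sec:lp} sets up a linear program and Section \ref{sec:merge} describes a merging procedure. Sections \ref{sec:base} and \ref{sec:two} contain the two parts of the proof, and Section \ref{sec:main} combines them. Section \ref{sec:concluding} lists open problems.

\section{Previous Work}\label{sec:previous}

\subsection{Degree or Diameter}

F\"urer and Raghavachari \cite{FR94} find a spanning tree whose maximum degree is within one of the optimum. For degree together with cost, the logarithmic guarantees of Ravi et al.\ \cite{RM+93} were followed by optimal cost with degrees $b_v+2$, due to Goemans \cite{Go06}, and with degrees $b_v+1$, due to Singh and Lau \cite{SL15}. Bansal \cite{Ba19} combined an additive degree guarantee with concentration bounds, and we use his theorem. None of these algorithms bounds the diameter.

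For diameter together with cost, Marathe et al.\ \cite{MR+98} obtain the guarantee $(O(\log n),O(\log n))$ by repeatedly merging clusters in pairs. Kapoor and Sarwat \cite{KS07} and Hershkowitz and Huang \cite{HH24} trade one factor against the other by merging many clusters in each round. None of these algorithms bounds the degree.

\subsection{Degree and Diameter Together}

If some spanning tree has maximum degree $B$ and diameter $D$, the algorithm of Ravi \cite{Ra94} finds one with degree $O(B\log n+\log^2n)$ and diameter $O(D\log n)$. For the closely related telephone broadcast problem, Elkin and Kortsarz \cite{EK06} obtain the ratio $O(\log n/\log\log n)$. These algorithms work in rounds, and each round may use the whole degree budget of a node again. K\"onemann, Levin and Sinha \cite{KLS05} respect a uniform degree bound exactly and approximate the diameter within $O(\sqrt{\log n})$. They need a complete graph with metric lengths, in which an overloaded node can always be bypassed.

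Besides Bansal's theorem, we borrow two ideas. One is the repeated merging of clusters \cite{RM+93,MR+98,KS07}. The other is to bound degrees by deleting a set of nodes and counting the parts that remain, as in the work of Win \cite{Wi89} and of F\"urer and Raghavachari \cite{FR94}. We count nodes that are far apart instead of connected components.

\section{Our Contributions}\label{sec:contributions}

\begin{theorem}\label{thm:main}
There is a randomized algorithm for the (Degree, Diameter, Total cost, Spanning tree) problem that runs in expected polynomial time. It either reports correctly that no feasible tree exists, or outputs a spanning tree in which every node $v$ has degree at most $b_v+17$, whose diameter is $O(D\log^{10}n)$ and whose cost is $O(C\log n)$.
\end{theorem}

\begin{center}
\begin{tabular}{|l|c|c|c|}\hline
 & Degree & Diameter & Total cost\\ \hline
Singh and Lau \cite{SL15} & $b_v+1$ & no bound & $C$\\ \hline
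Marathe et al.\ \cite{MR+98} & no bound & $O(D\log n)$ & $O(C\log n)$\\ \hline
Ravi \cite{Ra94} & $O(B\log n+\log^2 n)$ & $O(D\log n)$ & no bound\\ \hline
Theorem \ref{thm:main} & $b_v+17$ & $O(D\log^{10}n)$ & $O(C\log n)$\\ \hline
\end{tabular}

\medskip
{\bf Table 1. Guarantees for spanning trees in general graphs.}
\end{center}

Some violation of the degree bounds is unavoidable unless ${\bf P}={\bf NP}$, since the problem contains Hamiltonian path. So the degree guarantee is best possible apart from the value of the constant. The diameter factor is a higher power of $\log n$ than in \cite{Ra94,MR+98}. We have not optimized this power or the constant $17$. Searching over the budgets gives the corresponding guarantees for both (Degree, Diameter, Spanning tree) and (Diameter, Degree, Spanning tree).

Our approach is to fix a low-degree spanning tree $H$ and regard its edges as free. Only edges outside $H$ are counted against a node. In Section \ref{sec:base} we choose $H$ at random and find a cheap shallow tree $T$ that has $O(\log n)$ edges outside $H$ at each node, however large the $b_v$ are. In Section \ref{sec:two} we reduce this number to a constant by the following theorem. The {\em depth} of a rooted tree is the largest length of a path starting at the root.

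\begin{theorem}\label{thm:two}
Let $H$ and $T$ be spanning trees on the same $n$ nodes, rooted at $r$, with nonnegative edge lengths. Suppose that $T$ has depth at most $D_1$, that every edge of $H$ has length at most $D_1$, and that every node meets at most $\Delta$ edges of $T\setminus H$, where $\Delta\ge1$ is an integer. Then $H\cup T$ contains a spanning tree of depth $O(\Delta^2\log^6n)\cdot D_1$ in which every node meets at most $15$ edges outside $H$. Such a tree can be found in expected polynomial time.
\end{theorem}

To prove it, we first connect half of the nodes with a constant number of new edges per node. Repeating this $\log n$ times would bring back the logarithmic factor. We therefore let each connected node accept new edges in at most one later phase, chosen at random. An unconnected node can travel along $H$ to many different points of attachment, and with high probability one of them is open.

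\section{A Linear Program and a Random Tree}\label{sec:lp}

Throughout, $L=\lceil\log_2n\rceil$ and $r$ is a fixed root. We assume $C,D>0$. (If a budget is zero, delete the edges on which its function is positive, and raise the budget to $1$.) We delete all edges longer than $D$. We then replace $\ell(e)$ by $\lfloor n\ell(e)/D\rfloor+1$ and $D$ by $2n$. A feasible tree remains feasible, and any factor that we prove for the diameter holds for the original lengths after doubling. Now every length is an integer between $1$ and $D=2n$.

We look for a point $x$ of the spanning tree polytope of $G$ with the following properties.
\begin{enumerate}
\item[(P1)] $x(\delta(v))\le b_v$ for every node $v$, and $\sum_ec(e)x_e\le C$.
\item[(P2)] For every $t\ne r$ there is a probability distribution on the $t$--$r$ paths of length at most $D$ under which each edge $e$ is used with probability at most $x_e$.
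\end{enumerate}
Property (P2) is expressed by a unit flow in the layered graph with nodes $(v,i)$, $0\le i\le D$, where $i$ records the length travelled. The walks of such a flow can be shortened to paths. So this is a linear program that can be solved in polynomial time. A feasible tree gives a solution. If there is no solution we report infeasibility, and from now on we fix a solution $x$.

\begin{fact}[Bansal \cite{Ba19}]\label{fact:bansal}
There are an absolute constant $\beta$ and a randomized polynomial-time algorithm with the following property. Given a point $x$ of the spanning tree polytope and integers $b_v\ge x(\delta(v))$, it returns a spanning tree $H$ with $\deg_H(v)\le b_v+2$ for all $v$. The incidence vector $X$ of $H$ has expectation $x$, and for all $a\in[-1,1]^E$ and $\tau>0$,
\[ \Pr[\,a\cdot X-a\cdot x\ge\tau\,]\le\exp\left(-\frac{\tau^2}{2\beta\,(\sum_ea_e^2x_e+\tau/3)}\right). \]
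\end{fact}

Let $Z\subseteq E$. Take $a=-1$ on $Z$ and $a=0$ elsewhere, and take $\tau=x(Z)$. With $\gamma=3/(8\beta)$ we get
\begin{equation}\label{eq:miss}
\Pr[H\cap Z=\emptyset]\le e^{-\gamma\,x(Z)}.
\end{equation}

\section{Merging Terminals}\label{sec:merge}

Both parts of the proof use one procedure. A {\em network} is a rooted graph, possibly with parallel edges, that has nonnegative edge weights $w$ and a set of {\em free} edges forming a connected spanning subgraph. The other edges are {\em charged}. The {\em load} of a node in a subgraph is the number of charged edges of that subgraph meeting the node.

For a network $\Gamma$ and a node set $S$, let $\Gamma_S$ be obtained by deleting every charged edge with an end in $S$. All nodes and all free edges remain, so $\Gamma_S$ is connected. A node set is {\em $R$-scattered} in a graph if any two of its members are at distance more than $R$.

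\algbox{
{\sc Procedure Merge}:
\begin{itemize}
\item {\em Input:} A network $\Gamma$ with root $r$; a set $N$ of $m$ terminals with $r\notin N$; an integer $K\ge1$; positive numbers $R,\Lambda,M$; a mass $\mu(t)\in[0,M/2]$ for each $t\in N$. We put $\mu(r)=0$.
\item
\begin{enumerate}
\item Let $F$ be the forest with node set $N\cup\{r\}$ and no edges, and let $S=\emptyset$.
\item While $\Gamma_S$ has a path of weight at most $R$ between two components of $F$, choose such a path with no inner node in $F$. Add it to $F$ and give one mark to each of its ends. A node joins $S$ when it has $K$ marks.
\item Traverse each component of $F$ by an Euler tour that uses each edge twice. Start at $r$ in the component of $r$, and at a terminal otherwise. List the nodes of $N\cup\{r\}$ in order of first visit.
\item Cut each list greedily into segments. Extend a segment as long as its mass is at most $M$ and the tour from its first to its last member has weight at most $\Lambda$. The first member is the {\em leader} of all members.
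\end{enumerate}
\item {\em Output:} The forest $F$; for each $t\in N$ the path $P(t)$ in $F$ from $t$ to its leader; and the set $N'$ of leaders other than $r$.
\end{itemize}}

In Step 2, any path between two components contains a subpath between two components with no inner node in $F$. So the required choice is possible.

\begin{claim}\label{claim:merge}
Let $S$ be the set at the end of Step 2.
\begin{enumerate}
\item[(a)] Every load in $F$ is at most $K+2$. Also $w(F)\le Rm$ and $|S|\le2m/K$.
\item[(b)] Every path $P(t)$ has weight at most $\Lambda$. For each edge, the terminals whose paths use it have total mass at most $2M$.
\item[(c)] If every $R$-scattered set in $\Gamma_S$ has at most $1+z$ nodes, then
\[ |N'|\le z+2Rm/\Lambda+2\mu(N)/M. \]
\end{enumerate}
\end{claim}

\begin{proof}
(a) Each iteration of Step 2 joins two components, so there are at most $m$ iterations and at most $2m$ marks. A node enters $F$ with at most two edges. It gains further edges only as an end of a path, and it gains no charged edge after its $K$th mark.

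(b) The path $P(t)$ uses only edges traversed by the tour between the leader and $t$. Different segments occupy disjoint stretches of the tours, and each edge is traversed twice. So an edge serves at most two segments.

(c) When Step 2 ends, choosing one node from each component gives an $R$-scattered set in $\Gamma_S$. So there are at most $1+z$ components. Every segment other than the last of its component is closed for one of two reasons. Either the tour from its leader to the next leader has weight more than $\Lambda$, or its mass is more than $M/2$. The tours have total weight at most $2Rm$. Hence there are at most $1+z+2Rm/\Lambda+2\mu(N)/M$ segments, and one of them is led by $r$.
\end{proof}

\section{A Shallow Tree with Logarithmic Load}\label{sec:base}

We make $G$ a network by declaring the edges of the random tree $H$ free. We then apply {\sc Merge} repeatedly, halving the number of terminals each time. The main task is to show that $G_S$ has no large scattered set, with a bound that does not involve the $b_v$. Put
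\[ k=\lceil(10/\gamma)\ln n\rceil,\qquad\rho=20kD,\qquad\lambda_m=\frac{mkD}{48C}\quad(1\le m<n). \]
The weight $w_m(e)$ is $\ell(e)$ for $e\in H$, and $\ell(e)+\lambda_mc(e)$ for $e\notin H$.

\algbox{
{\sc Algorithm Shallow-Tree}:
\begin{itemize}
\item {\em Input:} The graph $G$ and the solution $x$ of Section \ref{sec:lp}.
\item
\begin{enumerate}
\item Sample $H$ by Fact \ref{fact:bansal}. Let $N_0=V\setminus\{r\}$.
\item For $j=0,\ldots,L-1$, stopping if $N_j$ is empty, run {\sc Merge} on $N_j$ with weights $w_{|N_j|}$, zero masses, $M=1$, $K=32$, $R=14\rho$ and $\Lambda=8R$. Call the resulting forest $F_j$ and the resulting set of leaders $N_{j+1}$.
\item Let $T$ be a shortest path tree from $r$, under $\ell$, in $H\cup\bigcup_jF_j$.
\end{enumerate}
\item {\em Output:} The spanning trees $H$ and $T$.
\end{itemize}}

For the analysis, fix $m$ and $S\subseteq V$, and write $\lambda=\lambda_m$ and $S^+=S\cup\{r\}$. Let $G^\circ$ be obtained from $G$ by deleting the nodes of $S^+$. Give {\em every} edge of $G^\circ$ the weight $\ell+\lambda c$. Let $d$ be the resulting distance, and let $\Ball(v,\theta)$ be the set of nodes of $G^\circ$ at distance at most $\theta$ from $v$. We define the following objects by a fixed rule. None of them depends on $H$.
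\begin{itemize}
\item The {\em sites} are a maximal $4D$-scattered set in $G^\circ$. For a site $p$, let $E_p$ be the set of edges of $G$ from $\Ball(p,2D)$ to $S^+$. The site is {\em good} if $x(E_p)\ge1/2$, and {\em bad} otherwise.
\item The {\em centers} are a maximal $4\rho$-scattered set in $G^\circ$. For a center $q$, let $I(q)$ be the set of sites in $\Ball(q,\rho+4D)$. The center is {\em rich} if $I(q)$ contains at least $k$ good sites.
\end{itemize}
The balls $\Ball(p,2D)$ are pairwise disjoint, and so are the sets $E_p$. The balls $\Ball(q,2\rho)$ are also pairwise disjoint, and $\Ball(p,2D)\subseteq\Ball(q,2\rho)$ for $p\in I(q)$. Finally, call a center $q$ {\em tied} if $H$ has an edge from $\Ball(q,2\rho)$ to $S^+$.

\begin{claim}\label{claim:rich}
With probability at least $1/4$, we have $c(H)\le2C$ and, for all $m$ and $S$, at most $|S|$ rich centers are untied.
\end{claim}

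\begin{proof}
By Markov's inequality, $c(H)>2C$ has probability at most $1/2$. Fix $m$, a set $S$ of size $j$, and $j+1$ rich centers. The union of the sets $E_p$, over the sites $p\in I(q)$ of these centers $q$, has $x$-value at least $(j+1)k/2$. If all these centers are untied, then $H$ misses this union. By (\ref{eq:miss}) this has probability at most $n^{-5(j+1)}$. There are at most $n\cdot n^j\cdot n^{j+1}$ choices of $m$, $S$ and the centers. So the second condition fails with probability at most $\sum_{j\ge0}n^{-3(j+1)}\le1/4$.
\end{proof}

\begin{claim}\label{claim:poor}
If $c(H)\le2C$, then at most $m/8$ centers are neither rich nor tied.
\end{claim}

\begin{proof}
Let $p$ be a bad site. Draw a path from $p$ to $r$ as in (P2), and follow it to its first node outside $\Ball(p,2D)$. This node lies in $S^+$ with probability at most $x(E_p)<1/2$. Otherwise the part followed lies in $G^\circ$, has weight more than $2D$, and has length at most $D$. Its cost is then more than $D/\lambda$. Hence the edges with an end in $\Ball(p,2D)$ satisfy $\sum_ec(e)x_e\ge D/(2\lambda)$. An edge meets at most two of these balls, so there are at most $4\lambda C/D$ bad sites. Therefore at most $4\lambda C/(kD)$ centers $q$ have $k$ or more bad sites in $I(q)$.

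Any other center $q$ that is not rich has $|I(q)|<2k$. Suppose that it is also untied. Follow $H$ from $q$ towards $r$, up to the first node $u$ outside $\Ball(q,\rho)$. As $q$ is untied, $u$ lies in $G^\circ$, and $d(q,u)>\rho$. Assign to each node before $u$ on this path a site within distance $4D$ of it. That site belongs to $I(q)$.

Now travel from $q$ to $u$ as follows. Jump to the last node before $u$ that has the same site as the current node, take the next edge of the path, and repeat. There are at most $2k$ jumps, each over a distance of at most $8D$. There are at most $2k$ edges, each of length at most $D$. Let $Y_q$ be the set of edges of $H$ with an end in $\Ball(q,\rho)$. Then
\[ 20kD=\rho<d(q,u)\le16kD+2kD+\lambda c(Y_q), \]
so $c(Y_q)>2kD/\lambda$. An edge lies in at most two sets $Y_q$, so there are at most $2\lambda C/(kD)$ such centers. The two bounds add up to $6\lambda C/(kD)=m/8$.
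\end{proof}

\begin{lemma}\label{lemma:scattered}
With probability at least $1/4$, we have $c(H)\le2C$ and the following holds for all $m$ and $S$. Under the weights $w_m$, every $14\rho$-scattered set in $G_S$ has at most $1+2|S|+m/8$ nodes.
\end{lemma}

\begin{proof}
Assume the event of Claim \ref{claim:rich}. By Claim \ref{claim:poor}, at most $|S|+m/8$ centers are untied. The graph $G^\circ$ is a subgraph of $G_S$, and $w_m\le\ell+\lambda c$. So in $G_S$ every node outside $S^+$ is within distance $4\rho$ of a center. A tied center is within distance $2\rho+D$ of $S^+$, since the edge of $H$ that ties it is free and has weight at most $D$. Thus every node is within distance $7\rho$ of a node of $S^+$ or of an untied center. There are at most $1+2|S|+m/8$ of these. Each is within distance $7\rho$ of at most one member of a $14\rho$-scattered set.
\end{proof}

\begin{theorem}\label{thm:shallow}
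With probability at least $1/4$, {\sc Algorithm Shallow-Tree} returns trees $H$ and $T$ such that $\deg_H(v)\le b_v+2$ for all $v$, every node meets at most $34L$ edges of $T\setminus H$, the depth of $T$ is $O(D\log^2n)$, and $c(H\cup T)=O(C\log n)$.
\end{theorem}

\begin{proof}
Assume the event of Lemma \ref{lemma:scattered}, and consider a call of {\sc Merge} with $m$ terminals. By Claim \ref{claim:merge}(a), $|S|\le m/16$. So Claim \ref{claim:merge}(c) applies with $z=m/4$ and gives $|N'|\le m/4+m/4=m/2$. As $|N_0|<2^L$, no terminals remain after $L$ calls.

Following leaders therefore takes any node to $r$ along at most $L$ paths, each of length at most $\Lambda=O(D\log n)$. This bounds the depth. Each forest has loads at most $34$. Its charged edges cost at most $w_m(F_j)/\lambda_m\le14\rho m/\lambda_m=O(C)$. Summing over the at most $L$ forests and adding $c(H)\le2C$ completes the proof.
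\end{proof}

\section{Reducing the Load to a Constant}\label{sec:two}

In this section we prove Theorem \ref{thm:two}. Costs play no part here, and the weight of an edge is its length. Put $s=200L$.

\subsection{Connecting Half of the Nodes}

We again build a hierarchy by repeated merging. This time each level reduces the bound on the number of terminals by the factor $s$. We then assemble the levels from the top down, and stop each path as soon as it meets the part already built. A node may receive paths from only two consecutive levels. Higher levels have so few terminals that this rule disconnects little mass.

\algbox{
{\sc Algorithm Half-Cover}:
\begin{itemize}
\item {\em Input:} A network $\Gamma$ with a root $r^*$ that meets no charged edge; a set $Y$ of {\em ports}, each joined to $r^*$ by a free edge of length $0$; a number $R>0$. The remaining nodes form a set $N_0$ of size $n'<n$.
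\item
\begin{enumerate}
\item Give each node of $N_0$ mass $1$. For $j=0,\ldots,L$, run {\sc Merge} on $N_j$ with radius $R$, $K=1$, $\Lambda=8sR$ and $M=s^{j+1}$. Call the output $F_j$, $P_j(\cdot)$ and $N_{j+1}$. The new mass of a leader in $N_{j+1}$ is the mass of its segment.
\item Let $U$ consist of $r^*$, the ports, and the free edges between them.
\item For $j=L,L-1,\ldots,0$, do the following simultaneously for all $t\in N_j$ that are not in $U$ but whose leader at level $j$ is in $U$.
\begin{enumerate}
\item Follow $P_j(t)$ up to its first node $y$ in $U$.
\item Call $y$ {\em blocked at level $j$} if it was hit at some level $j+2$ or higher. If the last edge followed is charged and $y$ is blocked, do nothing.
\item Otherwise add the path followed to $U$. If its last edge is charged, say that $y$ is {\em hit at level $j$}.
\end{enumerate}
\end{enumerate}
\item {\em Output:} The subgraph $U$.
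\end{itemize}}

Masses at level $j$ are at most $s^j$, so each call of {\sc Merge} has a valid input.

\begin{claim}\label{claim:load}
In $U$, every port has load at most $6$ and every other node has load at most $9$. Every node of $U$ is within distance $8sR(L+1)$ of $r^*$ in $U$.
\end{claim}

\begin{proof}
Every load in $F_j$ is at most $3$, by Claim \ref{claim:merge}(a). A node that is not a port thus receives at most $3$ charged edges at the level at which it enters $U$. Once in $U$, a node receives charged edges only by being hit. If $j$ is the highest level at which it is hit, it is blocked at all levels $j-2$ and lower. So hits contribute at most $6$ edges. Finally, a node added at any level is joined to the previous $U$ by a path of length at most $\Lambda=8sR$.
\end{proof}

\begin{lemma}\label{lemma:half}
Suppose that, for every node set $S$, every $R$-scattered set in $\Gamma_S$ has at most $1+|S|/(8s)$ nodes. Then $U$ contains at least half of $N_0$.
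\end{lemma}

\begin{proof}
At level $j$ we have $|S|\le2|N_j|$, and the total mass is at most $n'$. Claim \ref{claim:merge}(c) gives
\[ |N_{j+1}|\le\frac{|N_j|}{4s}+\frac{|N_j|}{4s}+\frac{2n'}{s^{j+1}}. \]
By induction, $|N_j|\le4n'/s^j$. In particular $N_{L+1}$ is empty.

For $v\in N_0$, put $t_0=v$, and let $t_{j+1}$ be the leader of $t_j$ at level $j$. This sequence reaches $r^*$ after at most $L+1$ steps, and we stop it there. The mass of a terminal $t\in N_j$ is the number of nodes $v$ with $t_j=t$. Say that $v$ is {\em lost at level $j$} if $P_j(t_j)$ contains a charged edge that meets a node blocked at level $j$. If $v$ is lost at no level, then downward induction on $j$ shows that $t_j$ is in $U$ after level $j$ is processed. Hence $v$ is in the final $U$.

Each terminal of $N_i$ causes at most one hit at level $i$. So the number of nodes blocked at level $j$ is at most
\[ \sum_{i\ge j+2}|N_i|\le\frac{8n'}{s^{j+2}}. \]
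Each of them meets at most $3$ charged edges of $F_j$. By Claim \ref{claim:merge}(b), each such edge is used by terminals of total mass at most $2s^{j+1}$. Hence at most $48n'/s$ nodes are lost at level $j$. Over all levels, at most $48(L+1)n'/s\le n'/2$ nodes are lost.
\end{proof}

\subsection{Connecting All of the Nodes}

Let $H$, $T$, $D_1$ and $\Delta$ be as in Theorem \ref{thm:two}. We may assume $D_1>0$. The edges of $H$ are free and those of $T\setminus H$ are charged. Put
\[ \sigma=\lceil64L\ln n\rceil,\qquad D_2=6\Delta\sigma D_1,\qquad R=96s\Delta D_2. \]

\algbox{
{\sc Algorithm Two-Trees}:
\begin{itemize}
\item {\em Input:} The trees $H$ and $T$, rooted at $r$.
\item
\begin{enumerate}
\item Let $A_0=\{r\}$, and let $J$ be the subgraph consisting of $r$ alone.
\item For $i=0,\ldots,L-1$, stopping if $A_i=V$, perform phase $i$:
\begin{enumerate}
\item {\em Draw} each node of $A_i$ independently with probability $1/(8L)$. The {\em ports} of this phase are the nodes drawn now and in no earlier phase.
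\item Form a network $\Gamma^i$ on $V\setminus A_i$, the ports, and a new root $r^*$. Keep all edges of $H\cup T$ inside $V\setminus A_i$. Redirect each free edge from $V\setminus A_i$ to $A_i$ so that it ends at $r^*$. Keep the charged edges from $V\setminus A_i$ to ports. Join each port to $r^*$ by a new free edge of length $0$.
\item Run {\sc Half-Cover} on $\Gamma^i$ with radius $R$. Add to $J$ the edges of $H\cup T$ that correspond to edges of its output. Let $A_{i+1}$ be the node set of $J$.
\end{enumerate}
\end{enumerate}
\item {\em Output:} A shortest path tree of $J$ rooted at $r$.
\end{itemize}}

The free edges of $\Gamma^i$ form a connected spanning subgraph, because $H$ joins every node to $A_i$. Every load in $\Gamma^i$ is at most $\Delta$. We must show that $\Gamma^i$ is still shallow, although most nodes of $A_i$ refuse charged edges. Some care is needed, because $A_i$ depends on the earlier draws.

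For $v\notin A_i$, the {\em anchor} $y_i(v)$ is the nearest ancestor of $v$ in $T$ that belongs to $A_i$. Fix a node $t$, and let $t=v_0,v_1,v_2,\ldots$ be the path in $H$ from $t$ to $r$. Consider the sequence $y_i(v_0),y_i(v_1),\ldots$, continued for as long as the path stays outside $A_i$. The {\em watch list} $W_i(t)$ consists of the first $\sigma$ distinct nodes of this sequence, or of all of them if there are fewer. It is {\em full} if it has $\sigma$ members. It is empty if $t\in A_i$.

\begin{claim}\label{claim:monotone}
If $j<i$ and $y\in W_i(t)\cap A_j$, then $y\in W_j(t)$.
\end{claim}

\begin{proof}
Let $a$ be the first index with $y_i(v_a)=y$. The nodes $v_0,\ldots,v_a$ lie outside $A_i$, and hence outside $A_j\subseteq A_i$. They have at most $\sigma$ distinct anchors in phase $i$. For any $v\notin A_i$, the node $y_j(v)$ is the first node of $A_j$ on the path in $T$ from $y_i(v)$ to $r$, counting $y_i(v)$ itself. Thus $y_j(v)$ is determined by $y_i(v)$. It follows that $v_0,\ldots,v_a$ have at most $\sigma$ distinct anchors in phase $j$, and that $y_j(v_a)=y$.
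\end{proof}

\begin{claim}\label{claim:port}
With probability at least $1/2$, for all $t$ and all phases $i$, if $W_i(t)$ is full then it contains a port of phase $i$.
\end{claim}

\begin{proof}
Fix $t$. Let $\xi$ be the number of pairs $(j,y)$ such that $y\in W_j(t)$ and $y$ is drawn in phase $j$. The list $W_j(t)$ is determined before the draws of phase $j$. So $\xi$ is stochastically dominated by a binomial variable with $L\sigma$ trials and success probability $1/(8L)$. Its mean is $\sigma/8$, and the Chernoff bound gives
\[ \Pr[\xi\ge\sigma/2]\le(e/4)^{\sigma/2}\le n^{-4}. \]
A member of $W_i(t)$ that was drawn in a phase $j<i$ belonged to $A_j$. By Claim \ref{claim:monotone} it belonged to $W_j(t)$, so it is counted in $\xi$. Hence, if $\xi<\sigma/2$, every full list $W_i(t)$ has at least $\sigma/2$ members that were not drawn before phase $i$.

Now condition on any history before phase $i$ in which $W_i(t)$ has at least $\sigma/2$ such members. The probability that none of them is drawn in phase $i$ is at most $e^{-\sigma/(16L)}\le n^{-4}$. A union bound over $t$ and $i$ bounds the probability of failure by $n(L+1)n^{-4}\le1/2$.
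\end{proof}

\begin{claim}\label{claim:radius}
In the event of Claim \ref{claim:port}, every node of $\Gamma^i$ is within distance $D_2$ of $r^*$.
\end{claim}

\begin{proof}
Ports are at distance $0$, so let $t\notin A_i$. Call the components of $T-A_i$ {\em pieces}. A piece has diameter at most $2D_1$. Its nodes have a common anchor, to which its top node is joined by an edge of $T$. Let $a$ be the first index at which one of the following holds:
\begin{enumerate}
\item[(i)] $v_{a+1}\in A_i$;
\item[(ii)] the piece of $v_a$ is joined to its anchor by a free edge of $T$;
\item[(iii)] the anchor of $v_a$ is a port.
\end{enumerate}
The list $W_i(t)$ either is not full or contains a port. In both cases $v_0,\ldots,v_a$ have at most $\sigma$ distinct anchors. The pieces of $v_0,\ldots,v_{a-1}$ are joined to their anchors by charged edges, and each anchor meets at most $\Delta$ of those. So $v_0,\ldots,v_a$ lie in at most $\Delta\sigma+1\le2\Delta\sigma$ pieces.

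These pieces are linked by edges of $H$. Hence we can travel from $t$ to the piece of $v_a$, crossing each piece at most once. In each of the cases (i)--(iii), one more edge of $\Gamma^i$ leads from this piece to $r^*$ or to a port. Each piece contributes at most $2D_1$, and the edge leaving it at most $D_1$. The total is at most $6\Delta\sigma D_1=D_2$.
\end{proof}

\begin{lemma}\label{lemma:residual}
In the event of Claim \ref{claim:port}, for every phase $i$ and every node set $S$, every $R$-scattered set in $\Gamma^i_S$ has at most $1+|S|/(8s)$ nodes.
\end{lemma}

\begin{proof}
Take a shortest path tree of $\Gamma^i$ from $r^*$, and delete its charged edges at $S$. This leaves at most $1+\Delta|S|$ subtrees of $\Gamma^i_S$, which together contain all nodes. By Claim \ref{claim:radius}, each has diameter at most $\theta=2D_2$. Put $\kappa=8s\Delta$, so that $R=6\kappa\theta$.

Let $X$ be $R$-scattered in $\Gamma^i_S$, with $|X|\ge2$. The graph $\Gamma^i_S$ is connected, and its edges have length at most $\theta$. For each $u\in X$, follow a shortest path in this graph to another member of $X$. For each $j=0,\ldots,\kappa-1$, select a node on it whose distance from $u$ lies in $[3j\theta,(3j+1)\theta)$.

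Two nodes selected for the same $u$ are more than $2\theta$ apart. Two nodes selected for different members of $X$ are more than $R-2(3\kappa-2)\theta=4\theta$ apart. So all selected nodes lie in different subtrees, and $\kappa|X|\le1+\Delta|S|$. This gives $|X|\le1+|S|/(8s)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:two}]
Assume the event of Claim \ref{claim:port}. By Lemmas \ref{lemma:half} and \ref{lemma:residual}, each phase connects at least half of the remaining nodes. As $n-1<2^L$, the final subgraph $J$ is spanning.

A node receives charged edges in at most two phases. By Claim \ref{claim:load}, it receives at most $9$ in the phase in which it joins $J$, and at most $6$ in the phase in which it is a port. Its load is therefore at most $15$.

By the same claim, every node added in phase $i$ is within distance $8sR(L+1)$ of $A_i$ in $J$. Since $s=O(L)$ and $\sigma=O(L^2)$, the depth of the output is at most
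\[ 8sR\,L(L+1)=O(s^2L^2\Delta^2\sigma)\cdot D_1=O(\Delta^2L^6)\cdot D_1. \]
Each run takes polynomial time and succeeds with probability at least $1/2$. We check the output and repeat until it meets these bounds.
\end{proof}

\section{The Tricriteria Algorithm}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Solve the linear program of Section \ref{sec:lp}. If it has no solution, then no feasible tree exists. Otherwise repeat {\sc Algorithm Shallow-Tree} until its output meets the bounds of Theorem \ref{thm:shallow}. The expected number of runs is at most $4$.

Every edge of $H$ has length at most $D$. So Theorem \ref{thm:two} applies to $H$ and $T$ with $\Delta=34L$ and $D_1=O(D\log^2n)$. In the resulting tree, node $v$ has degree at most $\deg_H(v)+15\le b_v+17$. The diameter is at most twice the depth, and hence is
\[ O(\Delta^2\log^6n)\cdot D_1=O(D\log^{10}n). \]
The tree is contained in $H\cup T$, so its cost is $O(C\log n)$.
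\end{proof}

The proof uses the existence of a feasible tree only to obtain $x$. Thus the same guarantees hold whenever the linear program has a solution.

\section{Concluding Remarks}\label{sec:concluding}

We have shown that a bound on the diameter, relaxed by a polylogarithmic factor, costs only an additive constant in the degree. The total cost can be kept within a logarithmic factor at the same time. Several questions remain.
\begin{enumerate}
\item Our results are for spanning trees, and we have not proved them for Steiner trees. Claim \ref{claim:radius} shortens a long path of $H$ by crossing pieces of $T$, which requires the nodes of that path to lie in $T$. Does Theorem \ref{thm:main} hold when only a set of terminals must be connected?
\item Can $17$ be replaced by $1$, as it can when there is no bound on the diameter?
\item Can the diameter factor be reduced to $O(\log n)$ while the degree violation stays constant?
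\item Is there a deterministic algorithm with the same guarantees?
\end{enumerate}

\end{document}
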